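\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\pdet}{\operatorname{det}^+}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\tA}{\tilde A}
\newtheorem{Th}{Theorem}[section]
\newtheorem{propo}[Th]{Proposition}
\newtheorem{lem}[Th]{Lemma}
\newtheorem{cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{rmk}[Th]{Remark}

\title{The determinant of a sparse Erd\H os--R\'enyi graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

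\begin{document}

\begin{abstract}
Let $A$ be the adjacency matrix of the random graph $G(n,c/n)$, and let $\pdet A$ be the product of the absolute values of its nonzero eigenvalues. For every $c>0$ we prove that
$$\frac1n\log\pdet A\longrightarrow\int_{x\ne0}\log|x|\dd\mu_c(x)$$
in probability, where $\mu_c$ is the limiting spectral law. Thus determinant approximation, which fails in general, holds for these graphs. The main step is a quantitative invertibility theorem at bounded mean degree. For large $t$, a uniform graph with minimum degree two has at most $n\exp(-t^{1/6})$ nonzero eigenvalues in $[-e^{-t},e^{-t}]$. In particular it has none of absolute value below $\exp(-(\log n)^6)$.
\end{abstract}
\maketitle

\section{Introduction}

The determinant of a large dense random symmetric matrix is well understood. Costello, Tao and Vu \cite{CTV} showed that a symmetric Bernoulli matrix is invertible with probability tending to one, and the log-determinant of a Wigner matrix obeys a central limit theorem \cite{TV,BM}. On the exponential scale, the determinant is given by the integral of $\log|x|$ against the limiting spectral law. Ben Arous, Bourgade and McKenna \cite{BBM} proved this for the expected absolute determinant in many models, including Erd\H os--R\'enyi graphs whose mean degree grows like a power of $n$. Lower bounds on the least singular value are available down to the connectivity threshold \cite{BR}.

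Much less is known when the mean degree $c$ stays bounded. The empirical spectral law still converges, to a law $\mu_c$ \cite{KSV,BL}, but a positive fraction of the eigenvalues vanish. This fraction was computed by Bordenave, Lelarge and Salez \cite{BLS11}. Ferber, Kwan, Sah and Sawhney \cite{FKSS} proved that the $k$-core is nonsingular for $k\ge3$, and Glasgow, Kwan, Sah and Sawhney \cite{GKSS} found the exact rank for $c\ne e$. These results decide which eigenvalues are zero. They do not say how small the others can be, and a single exponentially small eigenvalue changes the growth rate of their product.

Whether a normalized determinant converges to that of the local limit is the \emph{determinant approximation} problem, which goes back to L\"uck's approximation theorem \cite{Luck}. The upper bound always holds. The lower bound holds for Laplacians of connected graphs, by Lyons' theorem on tree entropy \cite{Lyons}, but Kammeyer \cite{Kam} has shown that it fails already for finite quotients of the Heisenberg group. For random matrices of bounded mean degree, the closest positive result is due to Sah, Sahasrabudhe and Sawhney \cite{SSS}. They treat a non-symmetric matrix with independent entries, shifted by almost any complex number. To our knowledge, the problem has remained open for the adjacency matrix of $G(n,c/n)$ itself.

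In this article we solve it for every $c>0$. More precisely, let $N_A^+(t)$ be the number of nonzero eigenvalues of $A$ in $[-e^{-t},e^{-t}]$. The problem is to show that
\begin{equation}\label{defD}
D_t(A):=\int_t^\infty N_A^+(u)\dd u
\end{equation}
is small compared with $n$ when $t$ is a large constant. We reduce this to the Karp--Sipser core, which is of linear size exactly when $c>e$. For the core we prove a stretched exponential bound on $N^+$ at all scales.

The proof for the core goes as follows. We remove some vertices of large degree and put them back one at a time. By the Schur complement formula, each step changes $\log|\det(A+i\eta)|$ by the logarithm of a quadratic form in the new column. The difference of these log-determinants at two values of $\eta$ is a smoothed count of small eigenvalues. Its increments are bounded, and they have a negative drift as soon as the corresponding eigenvectors are spread out. We obtain spreading from an expansion property of the graph.

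Several of these ideas come from earlier work. The extraction of vertices of large degree is from \cite{FKSS,GKSS}, and the subcriticality of sparse dependencies in the core is from \cite{GKSS}. A random walk on the small singular values, with spreading deduced from unique-neighbour expansion, is the method of \cite{SSS}. The decoupling of quadratic forms is from \cite{CTV}. What we add is an expansion estimate valid at all scales for graphs of minimum degree two, the smoothed count, which suits symmetric matrices, and the passage from the core to the whole graph.

\begin{rmk}
Since $A$ has integer entries, $\pdet A\ge1$. As in \cite{Luck}, this gives $N^+_A(t)\le Cn/t$. That is enough for the convergence of the rank, but it just fails to be integrable in \eqref{defD}, and it only bounds the least nonzero eigenvalue by $e^{-Cn}$.
\end{rmk}

\noindent{\bf Organization of the paper.} Section \ref{sec:main} contains the statements. In Section \ref{sec:det} we deduce Theorem \ref{thm:det} from Theorem \ref{thm:core}. The latter is proved in Section \ref{sec:core}, using Proposition \ref{prop:good}, whose proof is in Section \ref{sec:good}. The Appendix collects auxiliary lemmas.

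\medskip
\noindent{\bf Notations.} For a matrix $M$, $N_M(t)$ is the number of singular values in $[0,e^{-t}]$, $N_M^+(t)$ is the number in $(0,e^{-t}]$, and $\pdet M$ is the product of the nonzero ones (an empty product is $1$). We define $D_t(M)$ as in \eqref{defD}. In a graph, $d_v$ is the degree of $v$, $\Gamma(S)$ is the set of neighbours of $S$, and $\vol S=\sum_{v\in S}d_v$. We put $\ell(s)=\log(en/s)$. ``Whp'' means with probability tending to one, and $n$ is always large.

\section{Main results}\label{sec:main}

\begin{Th}\label{thm:det}
Fix $c>0$ and let $A$ be the adjacency matrix of $G(n,c/n)$. Then
$$\frac1n\log\pdet A\longrightarrow\int_{x\ne0}\log|x|\dd\mu_c(x)\in[0,\infty)$$
in probability and in $L^1$.
\end{Th}

The key estimate concerns the following model.

\begin{Def}
$\cK(n,m)$ is the uniform law on simple graphs with vertex set $V=\{1,\dots,n\}$, $m$ edges and minimum degree at least two. We always assume that $2m/n\to\alpha>2$. We write $\pi$ for the Poisson law of parameter $\lambda$ conditioned to be at least $2$, with $\lambda>0$ chosen so that $\pi$ has mean $\alpha$.
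\end{Def}

We use the following standard facts \cite{AFP,GKSS}. The degrees of $G\sim\cK(n,m)$ are independent truncated Poisson variables, conditioned on their sum (an event of probability of order $n^{-1/2}$) and reweighted by a bounded density. So their empirical law tends to $\pi$, and by Chebyshev's inequality there is $C_0\ge1$ such that whp
\begin{equation}\label{deg}
\sum_ve^{2d_v}\le C_0n .
\end{equation}
Given such degrees, $G$ is a uniform pairing of half-edges conditioned to be simple, an event of probability bounded away from zero. Hence $G$ converges locally, in probability, to the unimodular Galton--Watson tree with degree law $\pi$. Its spectral law converges to a limit $\hat\mu_\alpha$ \cite{BL}.

\begin{Th}\label{thm:core}
Let $A$ be the adjacency matrix of $G\sim\cK(n,m)$. For every $\eps>0$ there is $t_*$ such that, for $n$ large, with probability at least $1-\eps$,
$$N_A^+(t)\le n\exp(-t^{1/6})\qquad\text{for all }t\ge t_*,$$
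and the kernel of $A$ is supported on a set of at most $t_*$ vertices. In particular, whp every nonzero eigenvalue of $A$ has absolute value at least $\exp(-(\log n)^6)$.
\end{Th}

The assertion on the kernel is known in a sharper form \cite{GKSS}. The bounds on the nonzero eigenvalues are the new part.

To link the two models, delete repeatedly a leaf of $G(n,c/n)$ together with its neighbour, and discard isolated vertices. What remains does not depend on the order, and is called the \emph{Karp--Sipser core}. Let $x_*$ be the smallest root of $x=c\exp(-ce^{-x})$, and put
$$y_*=ce^{-x_*},\qquad v_c=(y_*-x_*)(1-x_*)/c .$$
One has $x_*=y_*$ if and only if $c\le e$. For $c>e$, the core has $(v_c+o(1))n$ vertices and mean degree $\alpha_c+o(1)$ whp, where $\alpha_c=(y_*-x_*)/(1-x_*)>2$. Given its vertex set and its number of edges, it has the law $\cK$ \cite{KS,AFP,GKSS}.

Let $\Tor A$ denote the torsion subgroup of $\Z^n/A\Z^n$.

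\begin{cor}\label{cor}
The following limits hold in probability.

$\bullet$ For $\cK(n,m)$, both $n^{-1}\log\pdet A$ and $n^{-1}\log|\Tor A|$ tend to $\int\log|x|\dd\hat\mu_\alpha$.

$\bullet$ For $G(n,c/n)$, $n^{-1}\log|\Tor A|$ tends to $0$ if $c\le e$, and to $v_c\int\log|x|\dd\hat\mu_{\alpha_c}$ if $c>e$.
\end{cor}

\begin{rmk}
Under $\cK(n,m)$ the matrix $A$ is invertible with probability bounded away from zero \cite{GKSS}, and on that event the corollary describes the ordinary determinant. We do not expect the exponent $6$ in Theorem \ref{thm:core} to be optimal. We also make no claim about fluctuations, or about the strict positivity of the limits in the corollary.
\end{rmk}

\section{Proof of Theorem \ref{thm:det}}\label{sec:det}

Let $E$ be the edge set, so that $|E|\le cn$ whp. We perform the leaf removal in rounds. In a round, every vertex adjacent to a leaf is deleted together with one such leaf, an isolated edge counting as a single pair. Let $A^{(L)}$ be the adjacency matrix of the non-isolated vertices left after $L$ rounds. Let $A^{\rm core}$ be that of the core, and let $k_L$ be the difference of their sizes.

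\begin{lem}\label{lem:rounds}
For every $\beta>0$ there is $L$ such that $k_L\le\beta n$ whp. If $c\le e$, the core has $o(n)$ vertices whp.
\end{lem}

\begin{proof}
In a rooted tree, call a vertex \emph{$j$-loose} if all its children are $(j-1)$-tight, and \emph{$j$-tight} if it has a $j$-loose child. No vertex is $0$-loose or $0$-tight. By induction, no vertex is both $j$-loose and $j$-tight.

We claim that a $j$-loose vertex $w$ is not deleted before its parent $v$, and that $v$ is deleted within $j$ rounds. By induction, each child of $w$ keeps a child of its own as long as it is present, so it is never a leaf attached to $w$. Hence, while $v$ is present, $w$ can only be deleted together with $v$. Also by induction, the children of $w$ are gone after $j-1$ rounds. If $v$ is still present then, $w$ is a leaf and $v$ is deleted in round $j$.

It follows that the root is deleted or isolated after $L+1$ rounds, unless it has no $L$-loose child and at least two children that are not $L$-tight. In the Poisson Galton--Watson tree, let $x_j$ and $y_j$ be the mean numbers of $j$-loose children and of children that are not $j$-tight. Then $x_0=0$, $y_j=ce^{-x_j}$ and $x_{j+1}=ce^{-y_j}$, so $(x_j,y_j)\to(x_*,y_*)$. The exceptional event has probability
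$$e^{-x_L}\,\p\big(\mathrm{Poisson}(y_L-x_L)\ge2\big)\underset{L\to\infty}\longrightarrow e^{-x_*}-e^{-y_*}(1+y_*-x_*)=v_c .$$
We conclude by the local convergence of $G(n,c/n)$ and the size of the core recalled above.
\end{proof}

Consider one round, with leaves $l_i$ attached to vertices $u_i$. Let $W$ be the matrix which fixes each $e_{l_i}$ and satisfies
$$We_{u_j}=e_{u_j}-\tfrac12\sum_iA_{u_ju_i}e_{l_i},\qquad We_v=e_v-\sum_iA_{vu_i}e_{l_i}\quad\text{for the other }v .$$
Then $W^TAW$ is the direct sum of blocks $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and of the adjacency matrix of the remaining graph. Moreover $W$ is invertible and $\|W\|_\HS^2\le n+2|E|$. Applying Lemma \ref{lem:pdet}(b) to each round gives, for $t,u\ge0$,
\begin{equation}\label{red1}
D_{t+Lu}(A)\le D_t(A^{(L)})+Le^{-u}(n+2|E|).
\end{equation}

Deleting a leaf and its neighbour lowers the rank by two. A minor of the smaller matrix, completed by the rows and columns of the deleted pair, keeps its absolute value. By Lemma \ref{lem:pdet}(a), we get $\pdet A^{(L)}\ge\pdet A^{\rm core}$. Lemma \ref{lem:pdet}(c) then gives
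\begin{equation}\label{red2}
D_t(A^{(L)})\le D_t(A^{\rm core})+2k_Lt+2\sqrt{k_L|E|}.
\end{equation}

Fix $\beta,\eps>0$. We can choose $t$ so that $D_t(A^{\rm core})\le\beta n$ with probability at least $1-\eps$. For $c>e$ this follows from Theorem \ref{thm:core}. For $c\le e$ it follows from Lemmas \ref{lem:rounds} and \ref{lem:pdet}(a). Next choose $L$ by Lemma \ref{lem:rounds}, and then $u$, so that the error terms in \eqref{red2} and \eqref{red1} are at most $\beta n$ whp. This proves
\begin{equation}\label{UI}
\lim_{t\to\infty}\limsup_{n\to\infty}\p\big(D_t(A)>3\beta n\big)=0\qquad\text{for every }\beta>0 .
\end{equation}

Denoting the singular values by $\sigma_i$, we have
\begin{equation}\label{ident}
\log\pdet A=\sum_i\log_+(e^t\sigma_i)-t\rank A-D_t(A).
\end{equation}
The bound $N_A^+(t)\le Cn/t$ of Lemma \ref{lem:pdet}(a) and the convergence of the spectral law show that $n^{-1}\rank A\to1-\mu_c(\{0\})$. Since $\sum\sigma_i^2=O(n)$, the first two terms on the right of \eqref{ident}, divided by $n$, tend to
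$$\int_{x\ne0}\log\max(|x|,e^{-t})\dd\mu_c(x).$$
This number is nonnegative, because $\pdet A\ge1$. As $t\to\infty$ it decreases to the integral in the theorem, and \eqref{UI} gives the convergence in probability. Finally $0\le\log\pdet A\le\sqrt{2n|E|}$, which gives uniform integrability.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
For $\cK(n,m)$, Theorem \ref{thm:core} gives \eqref{UI} and $\hat\mu_\alpha(\{0\})=0$, so the argument just given applies to $\pdet A$.

Let $b$ be the covolume of the lattice $\ker A\cap\Z^n$. The matrix $A$ maps the projection of $\Z^n$ on $(\ker A)^\perp$, which has covolume $1/b$, onto $A\Z^n$, which has covolume $b\,|\Tor A|$. Hence $\pdet A=b^2|\Tor A|$. On the event of Theorem \ref{thm:core}, $\ker A$ is the kernel of a $0$--$1$ matrix with at most $t_*$ columns, so $b$ is bounded. This proves the first assertion.

Deleting a leaf and its neighbour amounts to invertible integer row and column operations, so it does not change $\Tor A$. For $c>e$, apply the first assertion to the core. For $c\le e$, the core has $o(n)$ vertices, so that $|\Tor A|\le\pdet A^{\rm core}=e^{o(n)}$.
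\end{proof}

\section{Proof of Theorem \ref{thm:core}}\label{sec:core}

\subsection{Removing vertices of large degree}
Let $\Delta\ge4$ be an even integer and let $\delta>0$. Mark each vertex independently with probability $\delta$, and let $\cM$ be the set of marked vertices. Put
\begin{align*}
T&=\{\text{unmarked vertices with at least two unmarked neighbours}\},\\
Z&=\{\text{marked vertices of degree $\Delta$ with all their neighbours in }T\}.
\end{align*}
Every vertex has at least two neighbours outside $Z$. If the neighbourhoods of the vertices of $Z$ are replaced by any $\Delta$-subsets of $T$, then $T$, $Z$ and the number of edges are unchanged, and the minimum degree is still at least two. So, given $\cM$, $Z$ and $G-Z$, these neighbourhoods are independent uniform $\Delta$-subsets of $T$.

For $r\le|Z|$, let $G_r$ be $G$ without the $r$ vertices of $Z$ that have the largest labels. Let $A_r$ be its adjacency matrix and $\cF_r=\sigma(\cM,Z,G_r)$. Then $A_{r-1}$ is $A_r$ bordered by a vector $x_r$. Given $\cF_r$, this vector is the indicator of a uniform $\Delta$-subset of $T$. Up to an error $O(1/n)$ in total variation, we may regard it as a sum of $\Delta$ independent basis vectors, uniform on $T$.

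For a set $S$ of vertices, put
$$U(S)=\{u\in V\setminus Z:\ u\text{ has exactly one neighbour in }S\}.$$
If $S$ is contained in $G_r$, this set is the same in $G_r$ as in $G$. Given parameters $\gamma,\kappa,W_0,\zeta>0$, we put $\gamma_1=\min(\gamma/2,1/(4C_0))$ and $r_0=\lfloor\zeta n\rfloor$. A \emph{stopping set} is a set $S$ with $1\le|S|\le\gamma n$ and $U(S)=\emptyset$.

\begin{Def}
We say that $G_r$ is \emph{good} if
\begin{enumerate}
\item[(i)] its degrees satisfy \eqref{deg}, $|V\setminus T|\le\gamma_1n/2$ and $|Z|\ge r_0$;
\item[(ii)] $\sum_S e^{\kappa|S|}(|S|/n)^{2|U(S)|/3}\le W_0$, where $S$ runs over the sets of vertices of $G_r$ with $1\le|S|\le\gamma n$;
\item[(iii)] in $G_r$, no vertex of a stopping set belongs to $Z$ or is adjacent to $Z$.
\end{enumerate}
\end{Def}

This event belongs to $\cF_r$. If $G=G_0$ is good, then so is every $G_r$.

\begin{propo}\label{prop:good}
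There are $\gamma,\kappa>0$, depending only on $\alpha$, with the following property. For all $\eps>0$ and $\Delta$, one can choose $W_0,\delta,\zeta,t_0>0$ so that, for $n$ large, with probability at least $1-\eps$, $G$ is good and $N_{A_{r_0}}(t_0)\le r_0/2$.
\end{propo}

Fix $\eps>0$. Choose $R\ge60$ with $\sum_{r\ge R}e^{-r/800}\le\eps$, and put $\eps_1=\min(1/20,\eps/R)$. Then choose $\Delta$ with $(4/(\gamma_1\Delta))^{1/4}\le\eps_1/2$. The remaining parameters are given by Proposition \ref{prop:good}. In the rest of this section, constants may depend on all of these.

Let $S_0$ be the union of the stopping sets of $G-Z$. Let $K_0$ be the space of kernel vectors of $G-Z$ supported on $S_0$, and let $\Pi_0$ be the orthogonal projection on $K_0$. We put
$$\tA_r=A_r+\Pi_0,\qquad\cN_r(t)=N_{\tA_r}(t)\quad(t>0).$$
The matrix $\tA_{r-1}$ is $\tA_r$ bordered by $x_r$. By interlacing, $|\cN_{r-1}(t)-\cN_r(t)|\le1$.

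Suppose that $G_r$ is good. Its degrees are at most $\log n$. By (ii), its stopping sets have size at most $s_0:=\kappa^{-1}\log W_0$. So a union of two of them is again a stopping set, and (iii) shows that $S_0$ contains them all. Thus $|S_0|\le s_0$ and $U(S_0)=\emptyset$. By (iii) again, $K_0\subset\ker A_r$. Hence $\tA_r$ has the same spectrum as $A_r$, except that $\dim K_0$ zero eigenvalues are moved to $1$. Finally,
\begin{equation}\label{exp}
|U(S)|\ge\frac{\kappa|S|}{2\ell(|S|)}\qquad\text{whenever }S\supsetneq S_0\text{ and }|S|\le\gamma n .
\end{equation}
For $|S|\ge2s_0$ this follows from (ii). For smaller sets it holds because $U(S)\ne\emptyset$.

\subsection{Approximate kernel vectors are spread out}
Call a set $J$ \emph{admissible} if $|J|\le\Delta$ and no set $S$ of at most $\gamma n$ vertices of $G_r$ satisfies $\emptyset\ne U(S)\subset J$. The empty set is admissible. If $G_r$ is good and $J$ consists of $\Delta$ independent uniform points of $T$, then by (ii)
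\begin{equation}\label{adm}
\p(J\text{ is not admissible})\le\sum_{S:\,U(S)\ne\emptyset}(2\Delta/n)^{|U(S)|}\le2\Delta W_0n^{-1/3}.
\end{equation}

\begin{lem}\label{lem:spread}
There is a constant $C$ such that the following holds. Let $G_r$ be good and $J$ admissible. Let $1\le k\le n$, $a>0$ and $\rho=\exp(-C\ell(k)^4)$. Let $(w_v)$ be vectors of a Euclidean space, indexed by the vertices of $G_r$. Assume that $|w_v|\ge a$ for at least $k$ vertices $v\notin S_0$, and that
$$\Big|\sum_{v\sim u}w_v\Big|\le a\rho\qquad\text{for all }u\notin Z\cup J .$$
Then, for $\xi_1,\dots,\xi_d$ independent and uniform on $T$, and every vector $h$,
$$\p\big(|w_{\xi_1}+\dots+w_{\xi_d}-h|<a\rho/2\big)\le\big(2/(\gamma_1d)\big)^{1/2}.$$
\end{lem}

\begin{proof}
For $4a\rho\le b\le a$, put $S(b)=S_0\cup\{v:|w_v|\ge b\}$ and $s=|S(b)|\ge k$. Suppose that $s\le\gamma n$, and let $U=U(S(b))\setminus J$. This set is nonempty by \eqref{exp} and admissibility. Hence $|U|\ge|U(S(b))|/(2\Delta)\ge c_1s/\ell(s)$ for a constant $c_1>0$.

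Let $u\in U$. Its unique neighbour in $S(b)$ is not in $S_0$, because $U(S_0)=\emptyset$. So that neighbour carries a vector of norm at least $b$. By the hypothesis at $u$, there is a neighbour $v(u)\notin S(b)$ of $u$ with $|w_{v(u)}|\ge b/(2d_u)$.

Take $D=C'\ell(s)$ with $C'$ a large constant. By \eqref{deg},
$$\sum_{v:\,d_v>D}d_v\le C_0ne^{-D}<|U|/4 .$$
So at least half of the $u\in U$ satisfy both $d_u\le D$ and $d_{v(u)}\le D$. They give at least $|U|/(2D)$ distinct vertices $v(u)$. Therefore
$$|S(b/(2D))|\ge s\Big(1+\frac{c_1}{2C'\ell(s)^2}\Big).$$
Start from $b=a$ and iterate. The size exceeds $\gamma n$ after $O(\ell(k)^3)$ steps, and each step divides $b$ by $O(\ell(k))$. If $C$ is large, $b$ stays above $4a\rho$ throughout. Thus at least $\gamma n/2$ vertices satisfy $|w_v|\ge4a\rho$.

We deduce that, for every vector $y$, at least $\gamma_1n$ vertices satisfy $|w_v-y|\ge a\rho$. This is clear if $|y|\le2a\rho$. If $|y|>2a\rho$, every $u\notin Z\cup J$ has a neighbour $v$ with $|w_v-y|>|y|/2$, since otherwise $|\sum_{v\sim u}w_v|\ge d_u|y|/2>a\rho$. These neighbours form a set of volume at least $n/2$. By \eqref{deg} and the Cauchy--Schwarz inequality, it has at least $n/(4C_0)$ elements.

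Since $|V\setminus T|\le\gamma_1n/2$, we obtain $\p(|w_{\xi_1}-w_{\xi_2}|\ge a\rho)\ge\gamma_1/2$. Lemma \ref{lem:LO} concludes the proof.
\end{proof}

\begin{lem}\label{lem:step}
There is a constant $C_1$ such that the following holds when $G_r$ is good.
\begin{enumerate}
\item[(a)] Let $k\ge1$ and $t\ge C_1\ell(k)^4$. Let $\Pi$ be the projection on the span of $k$ orthonormal eigenvectors of $\tA_r$ with eigenvalues in $[-e^{-t},e^{-t}]$. Then
$$\p\big(|\Pi x_r|<e^{-C_1\ell(k)^4}\mid\cF_r\big)\le\eps_1 .$$
\item[(b)] If $\tA_r$ is invertible, then $\p\big(|x_r^T\tA_r^{-1}x_r|<e^{-C_1\ell(1)^4}\mid\cF_r\big)\le\eps_1$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Put $w_v=\Pi e_v$. The range of $\Pi$ is orthogonal to $K_0$, so $|\sum_{v\sim u}w_v|=|\Pi A_re_u|\le e^{-t}$ for all $u$. Since $\sum|w_v|^2=k$ and $|w_v|\le1$, at least $k/2$ vertices satisfy $|w_v|^2\ge k/(2n)$. If $k\ge4s_0$, at least $k/4$ of them lie outside $S_0$, and we apply Lemma \ref{lem:spread} with $J=\emptyset$.

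If $k<4s_0$, take one of the unit eigenvectors $y$. Write $y=y'+y''$, with $y'$ supported on $S_0$ and $y''$ supported outside $S_0$. Then $y'\perp K_0$. The columns of $A_r$ indexed by $S_0$ form an integer matrix with kernel $K_0$ and norm at most $\log n$. By Lemma \ref{lem:pdet}(a), its nonzero singular values are at least $(\log n)^{-s_0}$. Hence
$$|y'|\le(\log n)^{s_0}|A_ry'|\le(\log n)^{s_0}\big(e^{-t}+|y''|\log n\big).$$
As $|y|=1$, some $v\notin S_0$ satisfies $|w_v|\ge|y_v|\ge1/n$. We apply Lemma \ref{lem:spread} with this single vertex, noting that $\ell(k)$ is of order $\log n$.

(b) Write $x_r=X+Y$, each term being a sum of $\Delta/2$ independent basis vectors, and let $Y'$ be an independent copy of $Y$. Put $Q(x)=x^T\tA_r^{-1}x$ and $y=\tA_r^{-1}(Y-Y')$. By the Cauchy--Schwarz inequality, for $b>0$,
$$\p(|Q(X+Y)|<b)^2\le\p\big(|Q(X+Y)-Q(X+Y')|<2b\big)=\p(|X^Ty-h|<b),$$
where $h$ depends only on $Y$ and $Y'$.

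Let $J$ be the set of points making up $Y$ and $Y'$. By \eqref{adm}, with probability $1-o(1)$ these points are distinct, they avoid $S_0\cup\Gamma(S_0)$, and $J$ is admissible. Then $y\perp K_0$ and $A_ry=Y-Y'$. So $A_ry$ vanishes outside $J$, and some neighbour $v\notin S_0$ of $J$ satisfies $|y_v|\ge1/\log n$. Apply Lemma \ref{lem:spread} to $w_v=y_v$, with $k=1$ and $d=\Delta/2$. For $b=e^{-C_1\ell(1)^4}$ it bounds the last probability by $(4/(\gamma_1\Delta))^{1/2}+o(1)$.
\end{proof}

\subsection{Putting the vertices back}
For $0\le t<t'$ we use the smoothed count
$$\Phi_{t,t'}(M)=\log|\det(M+ie^{-t})|-\log|\det(M+ie^{-t'})|,$$
whose properties are listed in Lemma \ref{lem:border}. Starting from $r_0$ and $t_0$, define
$$r_{j+1}=\lfloor3r_j/4\rfloor,\qquad\tau_j=C_2\ell(r_j)^4,\qquad t_{j+1}=t_j+\ell(r_j)+\tau_j ,$$
where $C_2$ is a large constant. Let $j_*$ be the first index with $r_{j_*}<R$. Then $j_*=O(\log n)$ and $t_j=O((j+1)^5)$. We work on the event of Proposition \ref{prop:good}.

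\medskip\noindent\emph{\underline{Blocks of steps.}} We show that, outside an event of probability at most $\eps$,
\begin{equation}\label{inv}
\cN_{r_j}(t_j)\le r_j/2\qquad\text{for all }j\le j_* .
\end{equation}
This holds for $j=0$. Fix $j<j_*$ and write $r=r_j$, $r'=r_{j+1}$, $\tau=\tau_j$ and $k=\lfloor r/10\rfloor$.

For $r'<i\le r$, say that step $i$ \emph{fails} if $G_i$ is good, $\cN_i(t_{j+1})\ge k$, and $|\Pi x_i|<e^{-C_1\ell(k)^4}$. Here $\Pi$ is an $\cF_i$-measurable projection as in Lemma \ref{lem:step}(a), with $t=t_{j+1}$. Given $\cF_i$, a failure has probability at most $1/20$. By the Azuma--Hoeffding inequality, more than a tenth of these $r-r'\ge r/4$ steps fail with probability at most $e^{-r/800}$. By the choice of $R$, we may assume that this happens for no $j$.

Assume the inequality \eqref{inv} at $j$. If $\cN_i(t_{j+1})<k$ for some $i\in(r',r]$, interlacing gives
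$$\cN_{r'}(t_{j+1})\le k+r-r'\le0.35\,r+1\le r'/2 .$$
Otherwise, consider $\Phi=\Phi_{t_{j+1}-\tau,\,t_{j+1}}$. By Lemma \ref{lem:border}(a), $\Phi(\tA_r)\le\tau r/2+r$. By Lemma \ref{lem:border}(b), every step increases $\Phi$ by at most $\tau$. If $C_2$ is large, every step that does not fail decreases it by at least $0.9\,\tau$. Hence
$$(\tau-1)\,\cN_{r'}(t_{j+1})\le\Phi(\tA_{r'})\le\tau r/2+r-0.71\,\tau r/4 .$$
For $\tau\ge50$ this gives $\cN_{r'}(t_{j+1})\le0.35\,r\le r'/2$. So \eqref{inv} holds.

\medskip\noindent\emph{\underline{The last steps.}} Let $t\ge(\log n)^5$ and $0\le k\le R$. Suppose that $G_r$ is good and $\cN_r(t)\le k$. We claim that, with conditional probability at least $1-\eps_1$,
\begin{equation}\label{last}
\cN_{r-1}(8t)\le\max(k-1,0).
\end{equation}
If $\cN_r(3t)=0$, then Lemmas \ref{lem:step}(b) and \ref{lem:border}(c) give, with that probability,
$$\|\tA_{r-1}^{-1}\|\le e^{3t}+(1+\Delta e^{6t})e^t<e^{8t}.$$
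Otherwise $k\ge1$, and we use Lemma \ref{lem:step}(a) with one eigenvector. By Lemma \ref{lem:border}(a) and (b), with the same probability,
$$(t-1)\,\cN_{r-1}(3t)\le\Phi_{2t,3t}(\tA_{r-1})\le(k-1)t+O((\log n)^4).$$
This forces $\cN_{r-1}(3t)<k$, and proves \eqref{last}.

Apply \eqref{last} to the remaining $r_{j_*}<R$ steps. Outside an event of probability at most $R\eps_1\le\eps$, we obtain $\cN_0(C(\log n)^5)=0$ for a constant $C$. In particular $\tA_0$ is invertible, so $\ker A=K_0$ is supported on $S_0$. Moreover, \eqref{inv} and interlacing give
$$N_A^+(t_j)\le\cN_0(t_j)\le2r_j\le2(3/4)^jn\qquad(j\le j_*).$$
Since $t_j=O((j+1)^5)$, these bounds yield $N_A^+(t)\le C'n\exp(-t^{1/5}/C')$ for all $t\ge t_0$, with a constant $C'$. The total exceptional probability is at most $3\eps$, and Theorem \ref{thm:core} follows.\qed

\section{Proof of Proposition \ref{prop:good}}\label{sec:good}

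Let $\varphi$ be the generating function of $\pi$. We put
\begin{equation}\label{qnu}
q=\frac{\varphi''(0)}{\alpha}=\frac\lambda{e^\lambda-1},\qquad\nu=\frac{\varphi''(1)}\alpha=\frac{\lambda e^\lambda}{e^\lambda-1},\qquad\text{so that}\quad q\nu=\Big(\frac{\lambda/2}{\sinh(\lambda/2)}\Big)^2<1 .
\end{equation}
In Lemmas \ref{lem:count} and \ref{lem:hall} we condition on a degree sequence which satisfies \eqref{deg} and whose empirical law tends to $\pi$. At the price of a constant factor, probabilities may then be computed for the uniform pairing of the $2m$ half-edges.

\subsection{Small sets}

\begin{lem}\label{lem:count}
There are $\gamma,\kappa,\delta_0,C>0$, depending only on $\alpha$, such that for all $\Delta$, all $\delta\le\delta_0$ and every value of $\cM$ with $\vol\cM\le4\delta m$,
$$\E\sum_{1\le|S|\le\gamma n}e^{\kappa|S|}(|S|/n)^{2|U(S)|/3}\le C .$$
\end{lem}

\begin{proof}
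Let $H_S$ be the graph formed by the edges $uv$ with $v\in S$ and $u\notin Z$. Say that it has $i$ \emph{inner} edges, with both ends in $S$, and $j$ \emph{cross} edges, and put $k=i+j$. Every vertex of $S$ has degree at least two in $H_S$. So $|S|\le k\le\vol S\le\sqrt{C_0\gamma}\,n$. We record three facts.
\begin{itemize}
\item A vertex outside $S$ of degree one in $H_S$ belongs to $U(S)$.
\item A vertex $v\in S$ of degree two in $H_S$ is not in $Z$, so all its edges to $S$ lie in $H_S$. If it has one inner and one cross edge, it belongs to $U(S)$.
\item If such a vertex $v$ has $d_v\ge3$, its first half-edge outside $H_S$ is paired with a vertex of $\cM\setminus S$.
\end{itemize}

Fix $i$ and $j$, and put $y=(k/n)^{2/3}\le1$. We bound the expectation of $\sum y^{|U(S)|}$ over the sets $S$ with these values of $i$ and $j$. First choose the half-edges of $H_S$: $2i$ inner ones, $j$ cross ones at $S$, and $j$ outside $S$. They can be paired in $(2i-1)!!\,j!$ ways, each of probability at most $(2m-2k)^{-k}$. Then expose in turn the extra half-edges of the third fact. If $\gamma$ is small, each has the required partner with conditional probability at most $4\delta$.

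Give weights $z,a,b$ to the three kinds of half-edges. The expectation is then at most
\begin{equation}\label{gf}
\frac{(2i-1)!!\,j!}{(2m-2k)^k}\;z^{-2i}(ab)^{-j}\prod_v(1+f_v),
\end{equation}
where, with $\chi_v=1$ if $d_v=2$ and $\chi_v=4\delta$ otherwise,
$$f_v=yd_vb+\binom{d_v}2\Big(b^2+\chi_v(z^2+a^2+2yza)\Big)+\sum_{l\ge3}\binom{d_v}l\big((z+a)^l+b^l\big).$$

By \eqref{qnu}, we can fix $\bar q>q$ and $\bar\nu>\nu$ with $\theta:=\sqrt{\bar q\bar\nu}<1$. Note that $\bar q\le\theta$. If $\delta_0$ is small, then $\sum\binom{d_v}2\le m\bar\nu$ and $\sum\chi_v\binom{d_v}2\le m\bar q$. Choose
$$z^2=\frac i{m\bar q},\qquad a^2=\frac j{2m\bar q},\qquad b^2=\frac j{2m\bar\nu},$$
with the convention $0^0=1$. The quadratic terms of $\sum f_v$ without a factor $y$ contribute at most $i+j=k$. By \eqref{deg}, the other terms contribute $O(k(k/n)^{1/6})$. By Stirling's formula, \eqref{gf} is at most
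$$C\sqrt k\;\bar q^{\,i}\theta^j\exp\big(Ck(k/n)^{1/6}\big).$$
If $\gamma$ and $\kappa$ are small, this is at most $C\sqrt k\,e^{-2\kappa k}$. Since $|S|\le k$, summing over $i$ and $j$ proves the lemma.
\end{proof}

\subsection{Large independent sets}
The existence of near-perfect matchings in this model is due to Frieze and Pittel \cite{FP}. We need a form of Hall's condition that survives the deletion of a small fraction of the vertices.

\begin{lem}\label{lem:hall}
For every $\gamma>0$ there is $c_0>0$ such that whp every independent set $I$ of $G$ with $|I|\ge\gamma n$ satisfies $|\Gamma(I)|\ge|I|+c_0n$.
\end{lem}

\begin{proof}
We first show that, for some $c_1>0$, whp all such sets satisfy
\begin{equation}\label{volgap}
\vol\Gamma(I)\ge\vol I+c_1n .
\end{equation}
Fix integers $h\ge2\gamma n$ and $h'\in[h,h+c_1n]$. Put $u_1=h/2m$, $u_2=h'/2m$, $u_3=1-u_1-u_2$, and $\mathsf H=-\sum u_i\log u_i$. Giving weight $u_i^{d_v/2}$ to a vertex $v$ placed in the $i$-th part, we see that the number of pairs of disjoint sets $(I,B)$ with volumes $(h,h')$ is at most
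$$e^{m\mathsf H}\prod_v\big(u_1^{d_v/2}+u_2^{d_v/2}+u_3^{d_v/2}\big).$$
Each factor is at most $1$, and at most $(1-\gamma n/m)^{1/2}$ if $d_v\ge3$. So the product is at most $e^{-c_2n}$, with $c_2>0$ independent of $c_1$. The probability that all the half-edges of $I$ are paired into $B$ is
$$\binom{h'}h\frac{h!\,(2m-2h-1)!!}{(2m-1)!!}\le\exp\big(-m\mathsf H+c_2n/2\big)$$
if $c_1$ is small, by Stirling's formula. A union bound gives \eqref{volgap}.

Now cut each edge of $G$ independently with probability $p$, and end each of its two halves with a new leaf. Call the result $G^p$, and put $b=\alpha p/(1-p)$. After adding $\lfloor bpn/2\rfloor$ isolated edges, $G^p$ converges locally in probability to the unimodular Galton--Watson tree whose degree generating function is $(\varphi(x)+bx)/(1+b)$. By Theorem \ref{thm:BLS} and Lemma \ref{lem:F}, we can fix $p>0$ so that whp a maximum matching of $G^p$ misses at most $pc_1n/2$ vertices.

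Before cutting, choose an independent set $I$ of size at least $\gamma n$ that minimizes $|\Gamma(I)|-|I|$, if there is one. In $G^p$, the set $I$ together with the leaves attached to $\Gamma(I)$ is independent. Its neighbours lie in $\Gamma(I)$ or are leaves attached to $I$. So whp every matching of $G^p$ misses at least
$$|I|-|\Gamma(I)|+p\big(\vol\Gamma(I)-\vol I\big)-o(n)$$
vertices. Together with \eqref{volgap}, this proves the lemma with $c_0=pc_1/3$.
\end{proof}

\subsection{Conclusion of the proof}
Take $\gamma$ and $\kappa$ from Lemma \ref{lem:count}, and $c_0$ from Lemma \ref{lem:hall}. Whp $|\cM|\le2\delta n$ and $\vol\cM\le4\delta m$. A vertex outside $T$ is marked or has a marked neighbour, so $|V\setminus T|\le\gamma_1n/2$ if $\delta$ is small. In the marked limit tree, the root satisfies the definition of $Z$ with positive probability. So $|Z|\ge\zeta n$ whp for some $\zeta>0$, and (i) holds whp.

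By Lemma \ref{lem:count} and Markov's inequality, (ii) holds with probability at least $1-\eps/3-o(1)$, for a $W_0$ that does not depend on $\delta$.

Assume (ii), and let $S$ be a stopping set. Then $|S|\le s_0$, the graph $H_S$ has minimum degree at least two, and each of its edges meets $S$. So every vertex of $S\cup\Gamma(S)$ is within distance $3s_0+1$ of a cycle of length at most $3s_0$. The set of vertices with this last property does not depend on the marks, and its size is bounded in probability. If $\delta$ is small, it contains no marked vertex with probability at least $1-\eps/3$. This gives (iii).

It remains to bound $N_{A_{r_0}}(t_0)$. We may assume that $G$ is good, that the conclusion of Lemma \ref{lem:hall} holds, and that $|Z|\le c_0n$. Taking neighbourhoods in $G_{r_0}$, we claim that
\begin{equation}\label{halldef}
|S|-|\Gamma(S)|\le s_0\qquad\text{for every set }S .
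\end{equation}
Replacing $S$ by the independent set $S\setminus\Gamma(S)$ does not decrease the left side, so let $S$ be independent. If $|S|\ge\gamma n$, the left side is at most $|Z|-c_0n\le0$. Otherwise, as long as $U(S)\ne\emptyset$, remove from $S$ the neighbour of a vertex of $U(S)$. This does not decrease the left side, and it ends with a stopping set or the empty set. So \eqref{halldef} holds.

By Hall's theorem, deleting at most $s_0$ rows and as many columns from $A_{r_0}$ leaves a matrix with positive permanent. Following Godsil and Gutman \cite{GG}, give independent uniform signs to the nonzero entries of $A_{r_0}$, without imposing symmetry. The mean square of the corresponding minor equals this permanent. So some signing $B$ has corank at most $s_0$, and Lemma \ref{lem:pdet}(a) gives
$$N_B(t)\le s_0+Cn/t .$$

We now transfer this bound to $A_{r_0}$. In both matrices, set to zero the rows and columns of the vertices of degree more than $D$. This is a perturbation of rank at most $2C_0ne^{-2D}$. Call the new matrices $A'$ and $B'$; their norms are at most $D$. If the ball of radius $k$ around $v$ is a tree, then a closed walk of length $2k$ from $v$ uses each sign an even number of times, so
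$$\big((B'^TB')^k\big)_{vv}=(A'^{2k})_{vv}.$$
For each fixed $k$, whp this covers all but $o(n)$ vertices. By polynomial approximation on $[0,D^2]$, for fixed $t$ and $D$,
$$N_{A_{r_0}}(t+1)\le N_B(t)+4C_0ne^{-2D}+o(n).$$
For $D$ and $t$ large, the right side is at most $r_0/2$. Take $t_0=t+1$.\qed

\section{Appendix}

\subsection{Some inequalities for small singular values}
We write $\sigma_1\ge\sigma_2\ge\cdots$ for the singular values, so that $D_t(M)=\sum_{\sigma_i\ne0}\log_+(e^{-t}/\sigma_i)$.

\begin{lem}\label{lem:pdet}
Let $t,u\ge0$.
\begin{enumerate}
\item[(a)] $(\pdet M)^2$ is the sum of the squares of the minors of $M$ of order $\rank M$. If $M$ has integer entries and $N$ columns, then $\pdet M\ge1$ and
$$tN_M^+(t)+D_t(M)\le\sqrt N\,\|M\|_\HS .$$
\item[(b)] If $M$ is symmetric, $W$ is invertible and $B=W^TMW$, then
$$D_{t+u}(M)\le D_t(B)+e^{-u}\|W\|_\HS^2 .$$
\item[(c)] If $B$ is a principal submatrix of $M$ with $k$ fewer rows, and $\pdet M\ge\pdet B$, then
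$$D_t(M)\le D_t(B)+2kt+\sqrt{2k}\,\|M\|_\HS .$$
\end{enumerate}
\end{lem}

\begin{proof}
(a) The first assertion is the Cauchy--Binet formula. If $\pdet M\ge1$, then $tN_M^+(t)+D_t(M)\le D_0(M)\le\sum\log_+\sigma_i\le\sum\sigma_i$.

(b) Let $\dagger$ denote the Moore--Penrose inverse, and let $P$ be the projection on the range of $M$. The matrix $X=WB^\dagger W^T$ satisfies $MXM=M$, so $M^\dagger=PXP$. Put $k=N_M^+(t+u)$. The product of the $k$ largest singular values is submultiplicative, so
$$D_{t+u}(M)=\sum_{i\le k}\log\big(e^{-t-u}\sigma_i(M^\dagger)\big)\le\sum_{i\le k}\log\big(e^{-t}\sigma_i(B^\dagger)\big)+\sum_{i\le k}\log\big(e^{-u}\sigma_i(W)^2\big).$$
The first sum is at most $D_t(B)$. For the second, use $\log x\le x$.

(c) Apply the identity \eqref{ident} to $M$ and to $B$. Since $\rank M\ge\rank B$ and $\sigma_{i+2k}(M)\le\sigma_i(B)$, we get
$$D_t(M)-D_t(B)\le\sum_{i\le2k}\log_+\big(e^t\sigma_i(M)\big)\le2kt+\sum_{i\le2k}\sigma_i(M).\qedhere$$
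\end{proof}

\subsection{Adding a row and a column}

\begin{lem}\label{lem:border}
Let $M$ be real symmetric of size $N$. Let $|x|^2=\Delta\ge1$ and $M'=\left(\begin{smallmatrix}M&x\\x^T&0\end{smallmatrix}\right)$. Let $0\le t<t'$, $\tau=t'-t$ and $\Phi=\Phi_{t,t'}$.
\begin{enumerate}
\item[(a)] For $u\le t$, one has $(\tau-1)N_M(t')\le\Phi(M)\le\tau N_M(u)+Ne^{-2(t-u)}$.
\item[(b)] $\Phi(M')-\Phi(M)\le\tau$. If $\Pi$ projects on a span of eigenvectors of $M$ with eigenvalues in $[-e^{-t'},e^{-t'}]$, then also
$$\Phi(M')-\Phi(M)\le-\tau+\log\big(4\Delta/|\Pi x|^2\big).$$
\item[(c)] If $M$ is invertible and $x^TM^{-1}x\ne0$, then
$$\|M'^{-1}\|\le\|M^{-1}\|+\frac{1+\Delta\|M^{-1}\|^2}{|x^TM^{-1}x|}.$$
\end{enumerate}
\end{lem}

\begin{proof}
(a) A singular value $\sigma$ contributes $\frac12\log\frac{\sigma^2+e^{-2t}}{\sigma^2+e^{-2t'}}\in[0,\tau]$ to $\Phi(M)$. This is at least $\tau-1$ if $\sigma\le e^{-t'}$, and at most $e^{-2(t-u)}$ if $\sigma>e^{-u}$.

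(b) By the Schur complement formula, $\Phi(M')-\Phi(M)=\log|g(e^{-t})|-\log|g(e^{-t'})|$, where
$$g(\eta)=i\eta-x^T(M+i\eta)^{-1}x,\qquad\Im g(\eta)=\eta+\eta\,x^T(M^2+\eta^2)^{-1}x .$$
We have $|g'(\eta)|\le\Im g(\eta)/\eta\le|g(\eta)|/\eta$, which gives the first bound. The second follows from $|g(e^{-t})|\le2\Delta e^t$ and $\Im g(e^{-t'})\ge e^{t'}|\Pi x|^2/2$.

(c) With $y=(M^{-1}x,-1)$, one has $M'^{-1}=(M^{-1}\oplus0)-yy^T/(x^TM^{-1}x)$.
\end{proof}

\subsection{A Littlewood--Offord inequality}

\begin{lem}\label{lem:LO}
Let $X_1,X_2,\dots$ be independent, identically distributed vectors of a Euclidean space, with $\p(|X_1-X_2|\ge b)\ge p>0$. Then for every vector $h$,
$$\p(|X_1+\dots+X_d-h|<b/2)\le(pd)^{-1/2}.$$
\end{lem}

\begin{proof}
Kleitman's theorem \cite{Kl} states that, given $k$ vectors $y_i$ of norm at least $1$, at most $\binom k{\lfloor k/2\rfloor}\le2^k(k+1)^{-1/2}$ of the sums $\sum\pm y_i$ lie in any open ball of radius $1$. Generate each $X_i$ by drawing two independent copies and picking one with a fair coin. The number $k$ of pairs at distance at least $b$ dominates a binomial variable with parameters $d$ and $p$. Condition on the pairs and on the other coins, and apply the theorem to the half-differences. The probability is at most $\E(k+1)^{-1/2}\le(pd)^{-1/2}$.
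\end{proof}

\subsection{Matchings in locally tree-like graphs}
For a generating function $\psi$, put
$$F_\psi(t)=t\psi'(1-t)+\psi(1-t)+\psi\Big(1-\frac{\psi'(1-t)}{\psi'(1)}\Big)-1 .$$

\begin{Th}[Bordenave, Lelarge and Salez \cite{BLS13}]\label{thm:BLS}
Suppose that a sequence of finite graphs converges locally to the unimodular Galton--Watson tree whose degree law has finite mean and generating function $\psi$. Then the proportion of vertices missed by a maximum matching tends to $\max_{[0,1]}F_\psi$.
\end{Th}

\begin{lem}\label{lem:F}
Let $\varphi_b(x)=(\varphi(x)+bx)/(1+b)$. Then $\max_{[0,1]}F_{\varphi_b}=o(b)$ as $b\downarrow0$.
\end{lem}

\begin{proof}
Put $f(t)=\varphi'(1-t)/\alpha=(e^{\lambda(1-t)}-1)/(e^\lambda-1)$ and $g=f\circ f$. Then
$$F_\varphi'(t)=\varphi''(1-t)\big(g(t)-t\big).$$
The function $g$ fixes $0$ and $1$, and $g'(0)=g'(1)=q\nu<1$. Up to a constant, $\log g'(t)$ equals $-\lambda(t+f(t))$, which is strictly concave. So $g'=1$ at two points at most, and $g(t)-t$ has exactly one zero in $(0,1)$, where it passes from negative to positive. Since $F_\varphi(0)=F_\varphi(1)=0$, we get $F_\varphi<0$ on $(0,1)$.

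The function $F_{\varphi_b}(t)$ is smooth in $(b,t)$, with $F_{\varphi_b}(0)=0$ and $F_{\varphi_b}(1)=O(b^2)$. So its derivative in $b$ at $b=0$ vanishes at both maximizers of $F_\varphi$, and the lemma follows.
\end{proof}

\end{document}
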